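\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[mathscr]{euscript}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{asser}{Assertion}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\mb}[1]{{\mathbf #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\ms}[1]{{\mathscr #1}}

\begin{document}

\title[The wells of a Markov chain]{The wells of a Markov chain and
  the sharp higher-order Cheeger inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that a finite Markov chain whose generator has $k$ singular
  values below $\sigma$ has $k$ disjoint sets from which it escapes at
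  rate at most $C\sigma\log k$. The constant is universal, the chain
  need not be reversible, and the logarithm cannot be improved. For
  graphs this gives the optimal higher-order Cheeger inequality
  $\varphi_k\le C\sqrt{\lambda_k\log k}$, which answers a question of
  Lee, Oveis Gharan and Trevisan. We deduce that a large enough gap
  among the singular values forces a chain to be metastable, even when
  the number of wells is exponentially large.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec1}

A metastable Markov chain spends most of its time in a family of
disjoint sets, the wells, and the label of the well it occupies is
almost a Markov chain. Beltr\'an and Landim \cite{bl1, bl2} turned this
picture into a definition, Landim \cite{l} constructed the soft
topology in which the label converges, and Landim, Marcondes and Seo
\cite{lms} characterized the convergence by resolvent equations. In
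these works, as in the potential theoretic approach \cite{begk}, the
wells are part of the data. They have to be guessed from the model,
and small eigenvalues of the generator appear as a consequence.

This article deals with the opposite problem: to decide from the
generator alone whether wells exist, how many there are, and how long
they hold the chain. We show that each slow mode accounts for one
well, and we determine the exact order of the loss in the time scale.

\smallskip
\noindent{\bf 1. Wells and singular values.}
Let $X(t)$ be an irreducible continuous-time Markov chain on a finite
set $E$, with generator $\mc L$ and stationary distribution $\pi$. We
write $\mb P_x$, $\mb E_x$ for the law and the expectation of the
chain started at $x$, and $H_A=\inf\{t\ge 0: X(t)\in A\}$. Unless
otherwise stated, norms and scalar products are those of $L^2(\pi)$.
The singular values $0=\sigma_1<\sigma_2\le\dots\le\sigma_{|E|}$ of
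the generator are
\begin{equation*}
\sigma_k \;=\; \min_{\dim V=k}\;\max_{f\in V\setminus\{0\}}
\frac{\Vert \mc Lf\Vert}{\Vert f\Vert}\;\cdot
\end{equation*}
For a reversible chain they are the eigenvalues of $-\mc L$.

The \emph{escape rate} of a nonempty proper subset $W$ of $E$ is
\begin{equation*}
\lambda(W)\;=\;\frac 1{\Vert G_W\Vert}\;,\quad\text{where}\quad
(G_Wf)(x)\;=\;\mb E_x\Big[\int_0^{H_{W^c}}f(X(t))\,dt\Big]\;.
\end{equation*}
For a reversible chain $\lambda(W)$ is the lowest Dirichlet eigenvalue
of $W$, that is, the rate at which the chain leaves $W$ from
quasi-equilibrium. For $2\le k\le |E|$, let
\begin{equation*}
\Lambda_k\;=\;\min_{W_1,\dots,W_k}\;\max_{1\le i\le k}\lambda(W_i)\;,
\end{equation*}
the minimum being taken over families of $k$ disjoint nonempty sets.

\begin{theorem}
\label{t1}
There is a universal constant $C$ such that, for every finite
irreducible Markov chain and every $2\le k\le |E|$,
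\begin{equation*}
\frac{\sigma_k}{16}\;\le\;\Lambda_k\;\le\; C\,\sigma_k\,\log k\;.
\end{equation*}
\end{theorem}

The logarithm is needed for every $k$. Let $E=\{0,1\}^{k-1}$ and let
each coordinate flip at rate one, so that $\sigma_k=2$. The
logarithmic Sobolev inequality \cite{g} reads ${\rm Ent}_\pi(f^2)\le
\langle f,-\mc Lf\rangle$. By Jensen's inequality, ${\rm
  Ent}_\pi(f^2)\ge\Vert f\Vert^2\log(1/\pi(W))$ if $f$ vanishes
outside $W$. Among $k$ disjoint sets one has measure at most $1/k$.
Hence $\Lambda_k\ge\log k=(\sigma_k/2)\log k$.

\smallskip
\noindent{\bf 2. The higher-order Cheeger inequality.}
Consider a weighted graph on $E$, given by symmetric weights
$w(x,y)\ge0$, loops being allowed. We normalize the weights so that
$\pi(x)=\sum_y w(x,y)$ is a probability measure, and we assume that
$\pi(x)>0$ for all $x$. Let
\begin{equation}
\label{e1}
w(A,B)\;=\;\sum_{x\in A,\,y\in B}w(x,y)\;,\qquad
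\varphi(A)\;=\;\frac{w(A,A^c)}{\pi(A)}\;\cdot
\end{equation}
The $k$-way expansion $\varphi_k$ is the minimum of $\max_i
\varphi(A_i)$ over families of $k$ disjoint nonempty sets. Denote by
$0=\lambda_1\le\lambda_2\le\cdots$ the eigenvalues of the normalized
Laplacian $I-P$, where $P(x,y)=w(x,y)/\pi(x)$.

\begin{theorem}
\label{t2}
There is a universal constant $C$ such that, for every weighted graph
and every $2\le k\le |E|$,
\begin{equation*}
\varphi_k\;\le\; C\,\sqrt{\lambda_k\,\log k}\;.
\end{equation*}
\end{theorem}

The bound $\varphi_k\ge\lambda_k/2$ is elementary, and for $k=2$ the
theorem is the classical Cheeger inequality \cite{c, am, ls}. Miclo
\cite{m1} conjectured that $\varphi_k/\sqrt{\lambda_k}$ is bounded by
a function of $k$ alone. This was proved by Lee, Oveis Gharan and
Trevisan \cite{lot}, who obtained
\begin{equation*}
\varphi_k\le Ck^2\sqrt{\lambda_k}\;,\qquad
\Lambda_k\le Ck^6\lambda_k\;,\qquad
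\varphi_k\le C\sqrt{\lambda_{2k}\log k}\;.
\end{equation*}
A bound of the third type was found independently by Louis,
Raghavendra, Tetali and Vempala \cite{lrtv}. It has the right
dependence on $k$, but it yields fewer sets than there are small
eigenvalues. This loss is fatal in metastability, where one needs all
the wells, and where already $\lambda_{k+1}$ is of a larger order than
$\lambda_k$.

It was asked in \cite{lot} whether the factor $k^2$ can be replaced by
a power of $\log k$. Theorem \ref{t2} gives a positive answer, with
the power that the noisy hypercube shows to be optimal \cite{lot,
  lrtv}. We are not aware of an earlier proof of this bound. For
non-reversible chains, the second singular value was proposed as a
substitute for the spectral gap by Chatterjee \cite{ch}.

\smallskip
\noindent{\bf 3. Metastable Markov chains.}
Consider now a sequence of irreducible chains $X_N(t)$ on finite sets
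$E_N$, and integers $2\le k_N<|E_N|$. The index $N$ is omitted from
most of the notation. Let $\pi_*=\min_x\pi(x)$, and assume that
\begin{equation}
\label{e2}
\lim_{N\to\infty}\;\frac{\sigma_k}{\sigma_{k+1}}\;\log k\;
\log\frac1{\pi_*}\;=\;0\;.
\end{equation}
Note that $k\le1/\pi_*$. For a system of $N$ spins with
$\log(1/\pi_*)=O(N)$, condition \eqref{e2} holds as soon as
$\sigma_{k+1}/\sigma_k\gg N^2$, however many singular values lie below
the gap.

Given disjoint sets $\ms E^1,\dots,\ms E^k$, let $\Delta$ be the
complement of their union. Denote by $H_i$ the hitting time of
$\bigcup_{j\ne i}\ms E^j$, and by $Y_i$ the label of the set reached
at that time.

\begin{theorem}
\label{t3}
Assume \eqref{e2} and let $\theta_N=1/\sigma_k$. For $N$ large there
are disjoint nonempty sets $\ms E^1,\dots,\ms E^k$ and rates
$r(i,j)\ge0$, with $r(i,i)=0$ and $r(i):=\sum_jr(i,j)>0$, which have
the following properties as $N\to\infty$.
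\begin{enumerate}
\item[{\rm (a)}] Uniformly in $i$, $x\in\ms E^i$, $t\ge0$ and
  $J\subset\{1,\dots,k\}$,
\begin{equation*}
\mb P_x\big[H_i>t\,,\,Y_i\in J\big]\;=\;
e^{-r(i)t}\,\sum_{j\in J}\frac{r(i,j)}{r(i)}\;+\;o(1)\;.
\end{equation*}
\item[{\rm (b)}] Uniformly in $x\in E_N$ and $t\ge\theta_N$,
\begin{equation*}
\frac1t\;\mb E_x\Big[\int_0^t\mb 1\{X(s)\in\Delta\}\,ds\Big]\;=\;o(1)\;.
\end{equation*}
\item[{\rm (c)}] There are probability measures $\nu_i$ on $\ms E^i$
  and a random time $T$, independent of the chain and of mean
  $o(\theta_N)$, such that the law of $X(T)$ under $\mb P_x$ is within
  $o(1)$ of $\nu_i$ in total variation, uniformly in $i$ and $x\in\ms
  E^i$.
\item[{\rm (d)}] $1/320\le\theta_N\max_ir(i)\le5$ for $N$ large.
\end{enumerate}
\end{theorem}

Thus the chain equilibrates quickly in each well, spends a negligible
fraction of its time outside the wells, and leaves each well as a
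Markov chain with rates $r(i,j)$ would. When the number of wells is
fixed, this yields the convergence which defines metastability in
\cite{l}. Let $\Psi_N$ be equal to $i$ on $\ms E^i$ and to $N$ on
$\Delta$.

\begin{corollary}
\label{t4}
Assume \eqref{e2} with $k$ independent of $N$. Every subsequence has a
further subsequence along which $\theta_Nr(i,j)$ converges to finite
rates $q(i,j)$, not all zero. Along it, if $X_N(0)\in\ms E^i$, the
process $\Psi_N(X_N(t\theta_N))$ converges in the soft topology, on
every bounded time interval, to the Markov chain with rates $q$
started at $i$.
\end{corollary}

The idea of recovering metastable sets from a gap in the spectrum goes
back to Davies \cite{d}, who treated symmetric semigroups, with errors
that depend on $k$. A structure theorem free of dimension was proved
by Kitaev \cite{k} for almost idempotent channels. For Markov kernels
its hypothesis is a bound in total variation, uniform in the starting
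point, rather than a spectral one.

\smallskip
\noindent{\bf 4. The method.}
The proof of the upper bound in Theorem \ref{t1} has three steps.

\smallskip\noindent{\it Step 1:} Observe the chain at an exponential
time whose mean is a small multiple of $1/(\sigma_k\log k)$. It is
then enough to find $k$ disjoint sets whose expansion, for the
resulting kernel, is below a fixed constant. Errors of small constant
size become harmless.

\smallskip\noindent{\it Step 2:} Select sets one at a time, giving up
one dimension of the space of slow functions for each set. The
selection is made so that the remaining functions have little mass on
each of the sets already chosen. It can be continued as long as they
also have little mass on the union of these sets.

\smallskip\noindent{\it Step 3:} If the selection stops with $d$ sets
missing, the remaining functions must be spread over more than $d$ of
the chosen sets. Use them to cut $d$ of these sets in two. No set is
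cut twice, so the errors do not accumulate.

\smallskip
Several ingredients are borrowed. The spectral embedding, its isotropy
and its rounding by Gaussian vectors come from \cite{lot, lrtv}.
Square roots of shifted Gaussian densities were used for rounding in
\cite{bh}. Cutting a set of poor inner expansion in two is a basic
step in \cite{ot}, and running a walk for a long time in order to
study its expansion is a common device, see for instance \cite{abs}.
The new element is the alternative of Steps 2 and 3, which produces
exactly $k$ sets.

Section \ref{sec2} carries out Steps 2 and 3. Section \ref{sec3}
contains Step 1 and the proofs of Theorems \ref{t1} and \ref{t2}.
Theorem \ref{t3} and Corollary \ref{t4} are proved in Section
\ref{sec4}.

\section{Disjoint sets of small expansion}
\label{sec2}

Fix a weighted graph and recall \eqref{e1}. For $A\subset E$ and a
function $f$ defined on $A$, with values in $\bb R$ or in $\bb R^d$,
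let
\begin{equation*}
D_A(f)\;=\;\frac12\sum_{x,y\in A}w(x,y)\,|f(x)-f(y)|^2\;,\qquad
\Vert f\Vert_A^2\;=\;\sum_{x\in A}\pi(x)\,|f(x)|^2\;.
\end{equation*}
We write $D=D_E$. Since $\sum_yw(x,y)=\pi(x)$, we have $D(f)\le2\Vert
f\Vert^2$. A function has mean zero on $A$ if $\sum_{x\in
  A}\pi(x)f(x)=0$. The goal of this section is the following result.

\begin{proposition}
\label{p1}
For every $0<\delta<1$ there is $0<c(\delta)<1/2$ with the following
property. Let $k\ge2$, and suppose that
\begin{equation*}
D(f)\;\le\;\frac{c(\delta)}{\log k}\,\Vert f\Vert^2
\end{equation*}
for all $f$ in a space of real functions of dimension $k$. Then there
are $k$ disjoint nonempty sets $A_1,\dots,A_k$ with
$\varphi(A_i)\le\delta$.
\end{proposition}

We start with the usual level set argument.

\begin{asser}
\label{a1}
Let $f:A\to\bb R$ be a nonzero function with $D_A(f)\le\gamma\Vert
f\Vert_A^2$. There is a nonempty set $S\subset\{x\in A:f(x)\ne0\}$
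such that $w(S,A\setminus S)\le\sqrt{2\gamma}\,\pi(S)$.
\end{asser}

\begin{proof}
Let $S_t=\{x\in A:f(x)^2>t\}$. Then $\int_0^\infty\pi(S_t)\,dt=\Vert
f\Vert_A^2$, while, by the Cauchy--Schwarz inequality,
\begin{equation*}
\int_0^\infty w(S_t,A\setminus S_t)\,dt
=\frac12\sum_{x,y\in A}w(x,y)\,|f(x)^2-f(y)^2|
\le\sqrt{2D_A(f)}\;\Vert f\Vert_A\;.
\end{equation*}
One of the nonempty sets $S_t$ has therefore the required property.
\end{proof}

\begin{definition}
A nonempty set $A$ is \emph{tight} if $\varphi(S)\ge\varphi(A)$ for
every nonempty $S\subset A$.
\end{definition}

The boundary of a tight set cannot be concentrated on a part which is
weakly attached to the rest. This is what allows such a set to be cut
in two.

\begin{lemma}
\label{l1}
Let $A$ be tight. Suppose that there is a nonzero function $f:A\to\bb
R$, of mean zero on $A$, with $D_A(f)\le\gamma\Vert f\Vert_A^2$. Then
$A$ contains two disjoint nonempty sets $S_+$, $S_-$ such that
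\begin{equation*}
\varphi(S_\pm)\;\le\;\varphi(A)+2\sqrt{2\gamma}\;.
\end{equation*}
\end{lemma}

\begin{proof}
Let $S\subset A$. The weight of the boundary of $A\setminus S$ is
$w(A,A^c)-w(S,A^c)+w(S,A\setminus S)$. By tightness it is at least
$\varphi(A)[\pi(A)-\pi(S)]$. Hence $w(S,A^c)\le\varphi(A)\pi(S)+
w(S,A\setminus S)$, and so
\begin{equation}
\label{e3}
w(S,S^c)\;\le\;\varphi(A)\,\pi(S)+2\,w(S,A\setminus S)\;.
\end{equation}

Let $h$ minimize $D_A(h)/\Vert h\Vert_A^2$ among the nonzero functions
of mean zero on $A$, and let $\gamma'\le\gamma$ be the minimum. The
function $h$ takes both signs, and it is an eigenfunction of the
bilinear form associated with $D_A$. Its positive part $h_+$ satisfies
\begin{equation*}
D_A(h_+)\;\le\;D_A(h,h_+)\;=\;\gamma'\,\Vert h_+\Vert_A^2\;.
\end{equation*}
The same bound holds for the negative part $h_-$. Apply Assertion
\ref{a1} to $h_+$ and to $h_-$, and then use \eqref{e3}.
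\end{proof}

Let $V$ be a space of real functions with orthonormal basis
$f_1,\dots,f_d$, and let $F=(f_1,\dots,f_d):E\to\bb R^d$. The
\emph{mass} of $V$ on a set $A$ is
\begin{equation*}
m_V(A)\;=\;\Vert F\Vert_A^2\;.
\end{equation*}
The measure $m_V$ does not depend on the basis, its total mass is $d$,
and $m_{V'}\le m_V$ if $V'\subset V$. Moreover, the function $x\mapsto
F(x)\cdot e$ has norm one for every unit vector $e\in\bb R^d$.

For the rest of this section fix $k\ge2$ and $0<\eta\le1/4$, and
define the positive numbers $b$, $t$, $\epsilon$ by
\begin{equation}
\label{e4}
b=\frac\eta{32}\;,\qquad t^2=\frac8{b^2}\,\log\frac{5k}{\eta^2}\;,\qquad
\epsilon=\frac{2\eta}{t^2}=\frac{\eta^3}{4096\,\log(5k/\eta^2)}\;\cdot
\end{equation}

\begin{lemma}
\label{l2}
Let $V$ be a space of dimension $1\le d\le k$ on which
$D(f)\le\epsilon\Vert f\Vert^2$. Let $U\subset E$ satisfy
$m_V(U)\le\eta d$. Then there are a tight set $A$, disjoint from $U$,
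and a subspace $V'\subset V$ of dimension $d-1$, such that all
functions in $V'$ have mean zero on $A$ and
\begin{equation*}
\varphi(A)\;\le\;6\sqrt\eta\;,\qquad m_{V'}(A)\;\le\;\eta/2\;.
\end{equation*}
\end{lemma}

\begin{proof}
Let $F$ be as above, so that $D(F)\le\epsilon d$. Write $m=m_V$,
$E_0=\{x:F(x)\ne0\}$ and $u_x=F(x)/|F(x)|$ for $x\in E_0$. Two points
$x,y\in E_0$ are said to be \emph{close} if $u_x\cdot u_y>1-b$, that
is, if $|u_x-u_y|^2<2b$. For $z\in\bb R^d$ let
\begin{align*}
S(z)&=\big\{y\in E_0: z\cdot u_y\ge t(1-b/2)\big\}\;,\\
B(z)&=\big\{x\in S(z)\setminus U:
m\{y\in S(z): y\text{ is not close to }x\}\le\eta/4\big\}\;.
\end{align*}
For every $z$, the set $B=B(z)$ satisfies
\begin{equation}
\label{e5}
m(B)\le\eta/2\quad\text{or}\quad
u_x\cdot u_y\ge1-\eta/8\;\text{ for all }x,y\in B\;.
\end{equation}
Indeed, if $m(S(z))>\eta/2$ and $x,y\in B$, some point of $S(z)$ is
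close to both $x$ and $y$. Then $|u_x-u_y|^2<8b$, which means that
$u_x\cdot u_y>1-\eta/8$.

We next show that $B(z)$ supports a function of small energy for some
$z$. Let $Z$ be a standard Gaussian vector in $\bb R^d$, and denote by
$\bb P$, $\bb E$ the corresponding probability and expectation. Define
the random function
\begin{equation*}
g(x)\;=\;|F(x)|\,\exp\Big\{\frac t2\,Z\cdot u_x-\frac{t^2}4\Big\}\;,
\quad x\in E_0\;,
\end{equation*}
with $g=0$ outside $E_0$. For $x,y\in E_0$,
\begin{equation*}
\bb E[g(x)g(y)]\;=\;|F(x)|\,|F(y)|\,e^{-t^2|u_x-u_y|^2/8}\;.
\end{equation*}
In particular $\bb E\Vert g\Vert^2=d$. Since $t\ge2$,
\begin{align*}
\bb E\big[(g(x)-g(y))^2\big]
&\le\big(|F(x)|-|F(y)|\big)^2+\frac{t^2}4\,|F(x)|\,|F(y)|\,|u_x-u_y|^2\\
&\le\frac{t^2}4\,|F(x)-F(y)|^2\;.
\end{align*}
The final bound also holds if $x$ or $y$ lies outside $E_0$. Thus
\begin{equation}
\label{e6}
\bb E[D(g)]\;\le\;t^2\epsilon d/4\;=\;\eta d/2\;.
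\end{equation}

Fix $x\in E_0\setminus U$. As $g(x)^2/|F(x)|^2$ is the density of the
law of $Z+tu_x$ with respect to that of $Z$,
\begin{equation*}
\bb E\big[g(x)^2\,\mb 1\{x\notin B(Z)\}\big]\;=\;
|F(x)|^2\;\bb P\big[x\notin B(Z+tu_x)\big]\;.
\end{equation*}
Let $p=e^{-t^2b^2/8}=\eta^2/(5k)$. The event $x\notin S(Z+tu_x)$
requires $Z\cdot u_x<-tb/2$, and has probability at most $p$. If $y$
is not close to $x$, the event $y\in S(Z+tu_x)$ requires $Z\cdot
u_y\ge tb/2$, and also has probability at most $p$. By Markov's
inequality,
\begin{equation*}
\bb P\big[x\notin B(Z+tu_x)\big]\;\le\;p+\frac{4dp}\eta\;\le\;\eta\;.
\end{equation*}
Let $g_0=g\,\mb 1_{B(Z)}$. The last two displays and the hypothesis on
$U$ give $\bb E\Vert g-g_0\Vert^2\le2\eta d$, and hence $\bb E\Vert
g_0\Vert^2\ge(1-2\eta)d\ge d/2$. Since $D(g_0)\le2D(g)+4\Vert
g-g_0\Vert^2$, it follows from \eqref{e6} that
\begin{equation*}
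\bb E[D(g_0)]\;\le\;9\eta d\;\le\;18\,\eta\;\bb E\Vert g_0\Vert^2\;.
\end{equation*}
We may therefore fix a value $z$ of $Z$ for which $g_0\ne0$ and
$D(g_0)\le18\eta\Vert g_0\Vert^2$. Let $A$ minimize $\varphi$ among
the nonempty subsets of $B(z)$. This set is tight and disjoint from
$U$. Assertion \ref{a1}, applied to $g_0$ on $E$, shows that
$\varphi(A)\le6\sqrt\eta$.

It remains to choose $V'$. The functions of $V$ with mean zero on $A$
form a space of dimension at least $d-1$. If the first alternative in
\eqref{e5} holds, any subspace of it of dimension $d-1$ will do.

Suppose that the second alternative holds, and let $v=\sum_{y\in
  A}\pi(y)F(y)$. For $x\in A$,
\begin{equation*}
u_x\cdot v\;\ge\;(1-\eta/8)\sum_{y\in A}\pi(y)\,|F(y)|\;.
\end{equation*}
Hence $v\ne0$, and $e=v/|v|$ satisfies $u_x\cdot e\ge1-\eta/8$ on $A$.
Let $V'$ consist of the functions $F\cdot a$ with $a$ orthogonal to
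$e$. They have mean zero on $A$, and
\begin{align*}
m_{V'}(A)&=\sum_{x\in A}\pi(x)\,\big\{|F(x)|^2-(F(x)\cdot e)^2\big\}\\
&\le\big\{(1-\eta/8)^{-2}-1\big\}\,\Vert F\cdot e\Vert^2\;\le\;\eta/2\;.
\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition \ref{p1}]
Take $\eta=\delta^2/49$ and $c(\delta)=\eta^3/\{4096\,
[1+\log_2(5/\eta^2)]\}$. By \eqref{e4}, $c(\delta)/\log k\le\epsilon$.
Let $V_0$ be the space in the statement.

We construct recursively disjoint tight sets $A_1,\dots,A_n$, with
$\varphi(A_i)\le6\sqrt\eta$, and a space $V_n\subset V_0$ of dimension
$k-n$, such that for all $i\le n$
\begin{equation}
\label{e7}
\text{the functions in $V_n$ have mean zero on $A_i$, and }\;
m_{V_n}(A_i)\le\eta/2\;.
\end{equation}
Start with $n=0$. Given $n<k$, let $U=A_1\cup\dots\cup A_n$ and
$d=k-n$. If $m_{V_n}(U)\le\eta d$, Lemma \ref{l2} provides $A_{n+1}$
and $V_{n+1}$. Property \eqref{e7} is preserved for the earlier sets
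because $V_{n+1}\subset V_n$. If the construction reaches $n=k$, the
proposition is proved.

Otherwise it stops at some $n<k$ with $m_{V_n}(U)>\eta d$. Let
$F=(f_1,\dots,f_d)$ be an orthonormal basis of $V_n$, and write
$m=m_{V_n}$. Call an index $i\le n$ \emph{good} if
\begin{equation*}
m(A_i)>0\quad\text{and}\quad D_{A_i}(F)\le\frac{2\epsilon}\eta\,m(A_i)\;.
\end{equation*}
The sets $A_i$ are disjoint, so $\sum_iD_{A_i}(F)\le D(F)\le\epsilon
d$. The sets whose index is not good have therefore total mass at most
$\eta d/2$, and those with a good index have total mass larger than
$\eta d/2$. By \eqref{e7} each has mass at most $\eta/2$. Hence there
are more than $d$ good indices.

If $i$ is good, one of the functions $f_j$ does not vanish identically
on $A_i$ and satisfies $D_{A_i}(f_j)\le(2\epsilon/\eta)\Vert
f_j\Vert_{A_i}^2$. By \eqref{e7} it has mean zero on $A_i$. By Lemma
\ref{l1}, $A_i$ contains two disjoint nonempty sets of expansion at
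most
\begin{equation*}
6\sqrt\eta+4\sqrt{\epsilon/\eta}\;\le\;7\sqrt\eta\;=\;\delta\;.
\end{equation*}
Replace $A_i$ by these two sets for $d$ good indices $i$. The result
is a family of $n+d=k$ disjoint nonempty sets of expansion at most
$\delta$.
\end{proof}

\section{The escape rates}
\label{sec3}

We return to the Markov chain $X(t)$. For $\omega>0$ let $\mf
e_\omega$ be an exponential time of rate $\omega$, independent of the
chain, and let $R_\omega=\omega(\omega-\mc L)^{-1}$ be the transition
matrix from $X(0)$ to $X(\mf e_\omega)$. The symmetric weights
\begin{equation*}
w_\omega(x,y)\;=\;\tfrac12\,\big\{\pi(x)R_\omega(x,y)+\pi(y)R_\omega(y,x)\big\}
\end{equation*}
satisfy $\sum_yw_\omega(x,y)=\pi(x)$. Denote by $D_\omega$ and
$\varphi_\omega$ their Dirichlet form and their expansion, and by
$\pi_A$ the measure $\pi$ conditioned on $A$. Then
\begin{equation*}
D_\omega(f)=\langle f,f-R_\omega f\rangle\;,\qquad
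\varphi_\omega(A)=\mb P_{\pi_A}[X(\mf e_\omega)\notin A]\;.
\end{equation*}
Both $R_\omega$ and its adjoint $R_\omega^*$ are contractions, and
$\omega(R_\omega-I)=R_\omega\mc L=\mc LR_\omega$. It follows that
\begin{equation}
\label{e8}
D_\omega(f)\le\frac{\Vert f\Vert\,\Vert\mc Lf\Vert}\omega\;,\qquad
\max\big\{\Vert f-R_\omega f\Vert^2,\Vert f-R_\omega^*f\Vert^2\big\}
\le2D_\omega(f)\;.
\end{equation}

\begin{lemma}
\label{l3}
Let $k\ge2$ and $\delta\le1/6$, and let $A_1,\dots,A_k$ be disjoint
nonempty sets with $\varphi_\omega(A_i)\le\delta$. The sets
$W_i=\{x:R_\omega(x,A_i)>1/2\}$ are disjoint and nonempty, and
\begin{equation*}
\mb P_{\pi_{A_i}}\big[H_{W_i^c}\le\mf e_\omega\big]\;\le\;2\delta\;,\qquad
\lambda(W_i)\;\le\;2\omega\;.
\end{equation*}
\end{lemma}

\begin{proof}
The sets are disjoint because $\sum_iR_\omega(x,A_i)\le1$. Fix $i$ and
drop it from the notation. By the strong Markov property and the lack
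of memory of $\mf e_\omega$, conditionally on $H_{W^c}\le\mf e_\omega$
the event $X(\mf e_\omega)\notin A$ has probability at least $1/2$.
This gives the first bound, which implies that $W$ is not empty.
Furthermore,
\begin{equation*}
\frac{\omega\,\langle\mb 1_A,G_W\mb 1_A\rangle}{\pi(A)}\;\ge\;
\mb P_{\pi_A}\big[\mf e_\omega<H_{W^c}\,,\,X(\mf e_\omega)\in A\big]
\;\ge\;1-3\delta\;\ge\;\frac12\;,
\end{equation*}
so that $\Vert G_W\Vert\ge1/(2\omega)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Let $\omega=\sigma_k\log k/c(1/6)$. By \eqref{e8} and the definition
of $\sigma_k$, the weights $w_\omega$ satisfy the hypothesis of
Proposition \ref{p1} with $\delta=1/6$. Lemma \ref{l3} then gives
$\Lambda_k\le2\omega$, which is the upper bound.

For the lower bound, let $W_1,\dots,W_k$ attain the minimum
$\Lambda_k$, and take now $\omega=16\Lambda_k$. The matrix $G_{W_i}$
has nonnegative entries, so its norm is attained at some nonzero
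$h_i\ge0$. The function $\psi_i=G_{W_i}h_i$ is nonnegative, vanishes
outside $W_i$, and satisfies $\Vert h_i\Vert\le\Lambda_k
\Vert\psi_i\Vert$. Splitting at time $\mf e_\omega$ the integral which
defines $\psi_i$, we get
\begin{equation*}
\psi_i\;\le\;\omega^{-1}R_\omega h_i+R_\omega\psi_i\;.
\end{equation*}
Hence $D_\omega(\psi_i)\le\omega^{-1}\Vert\psi_i\Vert\,\Vert
h_i\Vert\le\Vert\psi_i\Vert^2/16$.

A pair of points meets at most two of the sets $W_i$. Thus, for
$f=\sum_ia_i\psi_i$,
\begin{equation*}
D_\omega(f)\;\le\;2\sum_ia_i^2D_\omega(\psi_i)\;\le\;\Vert f\Vert^2/8\;.
\end{equation*}
By \eqref{e8}, $\Vert f-R_\omega f\Vert\le\Vert f\Vert/2$, and so
$\Vert f\Vert/2\le\Vert R_\omega f\Vert$. Consequently,
\begin{equation*}
\Vert\mc LR_\omega f\Vert\;=\;\omega\,\Vert f-R_\omega f\Vert
\;\le\;\omega\,\Vert R_\omega f\Vert\;.
\end{equation*}
The functions $R_\omega f$ form a space of dimension $k$. Therefore
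$\sigma_k\le\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Both sides of the inequality are continuous in the weights, so we may
assume that the graph is connected. The generator $\mc L=P-I$ is
reversible, its Dirichlet form is $D$, and $\sigma_k=\lambda_k$. Let
$W_1,\dots,W_k$ attain $\Lambda_k$. The lowest Dirichlet eigenfunction
$f_i$ of $W_i$, extended by zero, satisfies $D(f_i)\le\Lambda_k\Vert
f_i\Vert^2$. By Assertion \ref{a1}, $W_i$ contains a nonempty set of
expansion at most $\sqrt{2\Lambda_k}$. It remains to apply Theorem
\ref{t1}.
\end{proof}

\begin{remark}
{\rm Finiteness of the state space is not essential in the reversible
case. Let $\mc D$ be the Dirichlet form of a conservative symmetric
Markov semigroup on a probability space, and suppose that its $k$-th
min--max value $\lambda_k$ is positive and finite. Let
$\omega=3\lambda_k\log k/c(1/6)$. The form $D_\omega$ is continuous in
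$L^2(\pi)$ and bounded by $\mc D/\omega$. There is thus a
$k$-dimensional space of simple functions on which
$D_\omega(f)\le(3\lambda_k/\omega)\Vert f\Vert^2$. Apply Proposition
\ref{p1} to the atoms of the finite partition they generate, with
weights $\langle\mb 1_a,R_\omega\mb 1_{a'}\rangle$. This gives
disjoint sets $A_i$ with $\varphi_\omega(A_i)\le1/6$. The functions
$f_i=(R_\omega\mb 1_{A_i}-1/2)_+$ have disjoint supports, $\mc
D(f_i)\le\omega\pi(A_i)$, and $\int_{A_i}f_i\,d\pi\ge\pi(A_i)/3$.
Hence $\mc D(f_i)\le9\omega\Vert f_i\Vert^2$. This applies, for
example, to the Laplacian of a closed connected Riemannian manifold,
with a constant independent of the dimension and of the curvature. The
bounds of \cite{lot} were carried over to general state spaces by
Miclo \cite{m2}.}
\end{remark}

\section{Applications to metastability}
\label{sec4}

Throughout this section we assume \eqref{e2} and take $N$ large. All
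terms $o(1)$ are uniform in the starting point and in the index of the
well. For a signed measure, $\Vert\mu\Vert_1=\sum_y|\mu(y)|$.

Choose $\delta=\delta_N\to0$ so slowly that $\omega=\sigma_k\log
k/c(\delta)$ still satisfies $\omega\log(1/\pi_*)\ll\sigma_{k+1}$.
Note that $\omega\ge\sigma_k$. By \eqref{e8}, Proposition \ref{p1} and
Lemma \ref{l3}, there are nonempty sets $A_i$ and disjoint sets $W_i$,
$1\le i\le k$, such that
\begin{equation}
\label{e9}
\mb P_{\pi_{A_i}}\big[H_{W_i^c}\le1/\omega\big]\;\le\;
e\,\mb P_{\pi_{A_i}}\big[H_{W_i^c}\le\mf e_\omega\big]\;\le\;2e\delta\;.
\end{equation}

Choose integers $n$ with $\log(1/\pi_*)\ll n\ll\sigma_{k+1}/\omega$.
Let $T$ be the sum of $n$ independent exponential times of rate
$\sigma_{k+1}/16$, independent of the chain. Its mean $\tau$ satisfies
$\omega\tau\to0$, and in particular $\tau=o(\theta_N)$. The transition
matrix from $X(0)$ to $X(T)$ is $K=R^n$, where
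$R=R_{\sigma_{k+1}/16}$.

Let $\Pi$ be the orthogonal projection onto the span of the first $k$
eigenfunctions of $\mc L^*\mc L$. Then $\Vert\mc L\Pi\Vert\le\sigma_k$
and $\Vert(I-\Pi)f\Vert\le\Vert\mc Lf\Vert/\sigma_{k+1}$. Hence, for
every $\alpha>0$,
\begin{equation}
\label{e10}
\Vert(I-\Pi)R_\alpha\Vert\;\le\;2\alpha/\sigma_{k+1}\;.
\end{equation}

\begin{asser}
\label{a2}
There is a real matrix $K'$ of rank at most $k$ such that $\Vert
K(x,\cdot)-K'(x,\cdot)\Vert_1=o(1)$.
\end{asser}

\begin{proof}
By \eqref{e10}, $\Vert(I-\Pi)R\Vert\le1/8$. By \eqref{e8},
\begin{equation*}
\Vert\Pi(R-I)\Vert^2\;=\;\Vert(R^*-I)\Pi\Vert^2\;\le\;
32\,\sigma_k/\sigma_{k+1}\;\to\;0\;.
\end{equation*}
Thus $\Vert R-\Pi\Vert\le1/4$. On the circle $|z|=1/2$ we have
$\Vert(z-\Pi)^{-1}\Vert\le2$. The resolvent of every operator on the
segment from $\Pi$ to $R$ is therefore defined on this circle, with
norm at most $4$. By continuity, the spectral projection
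\begin{equation*}
Q\;=\;\frac1{2\pi{\rm i}}\oint_{|z|=1/2}(z-R)^{-1}\,dz
\end{equation*}
has the same rank as $I-\Pi$. Inserting $z^n$ in the integral gives
$\Vert KQ\Vert\le2^{1-n}$. The matrix $K'=K(I-Q)$ is real and has rank
at most $k$. If $|f|\le1$, then $|(KQf)(x)|\le\pi_*^{-1/2}\,2^{1-n}$,
which tends to zero by the choice of $n$.
\end{proof}

We can now define the wells. Let $\gamma=2e\delta+2\omega\tau$, which
tends to zero, and let
\begin{equation*}
\ms E^i\;=\;\big\{x:\mb P_x[H_{W_i^c}\le T]\le\sqrt\gamma\,\big\}\;.
\end{equation*}
These sets are disjoint because $\ms E^i\subset W_i$. Let
$\mu_i=\pi_{A_i}K$. If $T'$ is an independent copy of $T$, \eqref{e9}
gives $\mb P_{\pi_{A_i}}[H_{W_i^c}\le T+T']\le\gamma$. By the Markov
property at time $T$ and Markov's inequality,
\begin{equation}
\label{e11}
\mu_i(\ms E^i)\;\ge\;1-\sqrt\gamma\;.
\end{equation}
Denote by $\nu_i$ the measure $\mu_i$ conditioned on $\ms E^i$. The
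next lemma is the place where we use that there are exactly $k$ wells.

\begin{lemma}
\label{l4}
For all $x\in E_N$, $K(x,\Delta)=o(1)$. For $x\in\ms E^i$, $\Vert
K(x,\cdot)-\nu_i\Vert_1=o(1)$.
\end{lemma}

\begin{proof}
Let $\mu_i'=\pi_{A_i}K'$. By Assertion \ref{a2} and \eqref{e11},
$\Vert\mu_i'-\nu_i\Vert_1=o(1)$. The probability measures $\nu_i$ have
disjoint supports. Hence, uniformly in $a\in\bb R^k$,
\begin{equation*}
\Big\Vert\sum_ia_i\mu_i'\Big\Vert_1\;\ge\;(1-o(1))\sum_i|a_i|\;.
\end{equation*}
The $k$ vectors $\mu_i'$ are thus linearly independent. They belong to
the row space of $K'$, whose dimension is at most $k$, and so they
span it. We may then write $K'(x,\cdot)=\sum_ia_i(x)\mu_i'$, and the
last display gives $\sum_i|a_i(x)|\le1+o(1)$. It follows that
\begin{equation*}
\Big\Vert K(x,\cdot)-\sum_ia_i(x)\,\nu_i\Big\Vert_1\;=\;o(1)\;.
\end{equation*}
This proves the first claim. If $x\in\ms E^i$, then
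$K(x,W_i^c)\le\sqrt\gamma$. This forces $\sum_{j\ne
  i}|a_j(x)|=o(1)$, and hence $a_i(x)=1+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Property (c) is the second claim of Lemma \ref{l4}. Property (b)
follows from the first claim, since $\tau=o(\theta_N)$ and
\begin{equation*}
\int_0^t\mb 1\{X(s)\in\Delta\}\,ds\;\le\;T+\int_0^t\mb 1\{X(s+T)\in\Delta\}\,ds\;.
\end{equation*}

We turn to (a). Under $\mb P_{\nu_i}$ the time $H_i$ is positive and
has a continuous distribution. Define the rates by
\begin{equation*}
\mb P_{\nu_i}[\,r(i)H_i>1\,]=e^{-1}\;,\qquad
r(i,j)=r(i)\,\mb P_{\nu_i}[Y_i=j]\;.
\end{equation*}
Since $H_i\ge H_{W_i^c}$, by \eqref{e11} and \eqref{e9},
\begin{equation*}
\mb P_{\nu_i}\big[H_i\le1/(2\omega)\big]\;\le\;
\mb P_{\pi_{A_i}}\big[H_{W_i^c}\le T+1/(2\omega)\big]+o(1)\;=\;o(1)\;.
\end{equation*}
Therefore $r(i)\le2\omega$, and $r(i)\tau=o(1)$.

Fix arbitrary sequences $i=i_N$ and $J=J_N$. It is enough to prove (a)
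along a subsequence of any given subsequence. Write $r=r(i)$, $H=H_i$,
$Y=Y_i$, and for $t\in\bb R$ let
\begin{equation*}
u_N(t)=\mb P_{\nu_i}[rH>t]\;,\qquad v_N(t)=\mb P_{\nu_i}[rH>t\,,\,Y\in J]\;.
\end{equation*}
By Helly's theorem we may assume that these functions converge
pointwise to nonincreasing functions $u$, $v$. Choose $\zeta_N\to0$
such that $rT\le\zeta_N$ with probability tending to one. Starting
from $x\in\ms E^i$, we have $H>T$ with probability $1-o(1)$. By the
Markov property at time $T$ and by (c),
\begin{equation}
\label{e12}
v_N(t)-o(1)\;\le\;\mb P_x[rH>t\,,\,Y\in J]\;\le\;v_N(t-\zeta_N)+o(1)\;.
\end{equation}
The middle term thus converges to $v(t)$, uniformly in $x\in\ms E^i$,
if $t>0$ is a continuity point of $v$. The same is true for $t=0$,
because $v_N$ is constant on $(-\infty,0]$.

Fix $s>0$ and start the chain from $\nu_i$. By Lemma \ref{l4}, at time
$s/r+T$ it lies in $\Delta$ with probability $o(1)$. If it does not
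lie in $\Delta$ and $H$ has not yet occurred, it lies in $\ms E^i$.
The Markov property at this time yields, in the limit,
\begin{equation}
\label{e13}
v(s+t)\;=\;u(s)\,v(t)\;,
\end{equation}
provided $u$ is continuous at $s$, $v$ is continuous at $s+t$, and
either $t=0$ or $t>0$ is a continuity point of $v$.

The same argument with $J=\{1,\dots,k\}$ gives $u(s+t)=u(s)u(t)$ for
almost all $s,t>0$. The right-continuous version of $u$ satisfies this
identity for all $s,t>0$. On $(0,\infty)$ it is therefore equal to
$e^{-as}$ for some $a\in[0,\infty]$, and by monotonicity so is $u$.
Since $u(1)=e^{-1}$, we have $a=1$. Taking $t=0$ in \eqref{e13} we
obtain $v(s)=e^{-s}v(0)$, first for almost all $s>0$ and then for all
$s\ge0$. This limit is continuous and vanishes at infinity, and the
probabilities in \eqref{e12} are monotone in $t$. Their convergence is
thus uniform in $t\ge0$. As $v_N(0)=\sum_{j\in J}r(i,j)/r(i)$,
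property (a) is proved.

It remains to prove (d). Let $\bar r=\max_ir(i)$, so that $\bar
r\tau\to0$. For $\alpha>0$, the lack of memory of $\mf e_\alpha$ gives
\begin{equation*}
\mb P_x[X(\mf e_\alpha)\in\Delta]\;\le\;
\mb P_x[\mf e_\alpha\le T]+\max_yK(y,\Delta)\;\le\;\alpha\tau+o(1)\;.
\end{equation*}
Together with (a), this shows that for any sequence $\alpha$ with
$\alpha\tau\to0$,
\begin{equation}
\label{e14}
\varphi_\alpha(\ms E^i)\;\le\;\frac{r(i)}{r(i)+\alpha}+o(1)\;.
\end{equation}
For $\alpha=10\bar r$ the right-hand side is at most $1/6$. By Lemma
\ref{l3} and Theorem \ref{t1}, $\sigma_k\le16\Lambda_k\le320\,\bar r$.

For the opposite bound, take $i$ with $r(i)=\bar r$, and let $f=\mb
1_{\ms E^i}/\sqrt{\pi(\ms E^i)}$. Choose $\alpha$ with $\bar
r\ll\alpha\ll1/\tau$, which implies $\alpha\ll\sigma_{k+1}$. By
\eqref{e14} and \eqref{e8}, $\Vert f-R_\alpha f\Vert\to0$. By
\eqref{e10} it follows that $\Vert f-\Pi f\Vert\to0$. Using \eqref{e8}
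again,
\begin{equation*}
\varphi_{\bar r}(\ms E^i)\;=\;D_{\bar r}(f)\;=\;D_{\bar r}(\Pi f)+o(1)
\;\le\;\sigma_k/\bar r+o(1)\;.
\end{equation*}
On the other hand, by (a), a chain started in $\ms E^i$ reaches
another well before $\mf e_{\bar r}$ with probability $1/2+o(1)$. From
there, with probability at least $1/2-o(1)$, it visits no further well
before $\mf e_{\bar r}$. Hence $\varphi_{\bar r}(\ms
E^i)\ge1/4-o(1)$, and $\bar r\le5\sigma_k$ for $N$ large.
\end{proof}

For a path $x$ with values in the positive integers, let $\mf R_mx$ be
the path which records the last point of $\{1,\dots,m\}$ visited by
$x$, and which equals $1$ before the first such visit. We use two
results of \cite{l}, both on a bounded time interval. First, a
sequence of laws converges in the soft topology if and only if, for
every $m$, their images under $\mf R_m$ converge in the Skorohod
topology to the image of the limit \cite[Theorem 4.1]{l}. Second, $\mf
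R_m$ is Skorohod continuous on paths with values in $\{1,\dots,m+1\}$
\cite[Lemma 2.9]{l}.

\begin{proof}[Proof of Corollary \ref{t4}]
By Theorem \ref{t3}(d), the numbers $\theta_Nr(i,j)$ are bounded, and
their limits along a subsequence do not all vanish. Let $\bb
X_N(t)=\Psi_N(X_N(t\theta_N))$, and let $\bb X$ be the chain with
rates $q$ started at $i$.

Apply Theorem \ref{t3}(a) and the strong Markov property at each
change of well. The successive values and holding times of $\mf R_k\bb
X_N$ converge jointly in law to those of $\bb X$, up to the first
visit to an absorbing state of $\bb X$, where the holding time tends
to infinity. In a bounded time interval $\bb X$ has almost surely
finitely many jumps, and none at the endpoint. Hence $\mf R_k\bb X_N$
converges to $\bb X$ in the Skorohod topology.

For $k\le m<N$ we have $\mf R_m\bb X_N=\mf R_k\bb X_N$. For $m<k$ we
have $\mf R_m\bb X_N=\mf R_m\cdots\mf R_{k-1}\mf R_k\bb X_N$, a
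continuous function of $\mf R_k\bb X_N$. Thus $\mf R_m\bb X_N$
converges to $\mf R_m\bb X$ for every $m$, which is convergence in the
soft topology.
\end{proof}

\begin{thebibliography}{99}

\bibitem{am} N. Alon, V. D. Milman: $\lambda_1$, isoperimetric
  inequalities for graphs, and superconcentrators. J. Combin. Theory
  Ser. B {\bf 38} (1985).

\bibitem{abs} S. Arora, B. Barak, D. Steurer: Subexponential
  algorithms for unique games and related problems. J. ACM {\bf 62}
  (2015).

\bibitem{bh} B. Barak, M. Hardt, I. Haviv, A. Rao, O. Regev,
  D. Steurer: Rounding parallel repetitions of unique games.
  Proceedings of FOCS 2008.

\bibitem{bl1} J. Beltr\'an, C. Landim: Tunneling and metastability of
  continuous time Markov chains. J. Stat. Phys. {\bf 140} (2010).

\bibitem{bl2} J. Beltr\'an, C. Landim: Tunneling and metastability of
  continuous time Markov chains II, the nonreversible case. J. Stat.
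  Phys. {\bf 149} (2012).

\bibitem{begk} A. Bovier, M. Eckhoff, V. Gayrard, M. Klein:
  Metastability and low lying spectra in reversible Markov chains.
  Comm. Math. Phys. {\bf 228} (2002).

\bibitem{ch} S. Chatterjee: Spectral gap of nonreversible Markov
  chains. arXiv:2310.10876.

\bibitem{c} J. Cheeger: A lower bound for the smallest eigenvalue of
  the Laplacian. In: Problems in Analysis, Princeton University Press
  (1970).

\bibitem{d} E. B. Davies: Metastable states of symmetric Markov
  semigroups II. J. London Math. Soc. (2) {\bf 26} (1982).

\bibitem{g} L. Gross: Logarithmic Sobolev inequalities. Amer. J. Math.
  {\bf 97} (1975).

\bibitem{k} A. Kitaev: Almost-idempotent quantum channels and
  approximate $C^*$-algebras. arXiv:2405.02434.

\bibitem{l} C. Landim: A topology for limits of Markov chains.
  arXiv:1310.3646.

\bibitem{lms} C. Landim, D. Marcondes, I. Seo: A resolvent approach to
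  metastability. J. Eur. Math. Soc. {\bf 27} (2025).

\bibitem{ls} G. F. Lawler, A. D. Sokal: Bounds on the $L^2$ spectrum
  for Markov chains and Markov processes: a generalization of
  Cheeger's inequality. Trans. Amer. Math. Soc. {\bf 309} (1988).

\bibitem{lot} J. R. Lee, S. Oveis Gharan, L. Trevisan: Multiway
  spectral partitioning and higher-order Cheeger inequalities. J. ACM
  {\bf 61} (2014).

\bibitem{lrtv} A. Louis, P. Raghavendra, P. Tetali, S. Vempala: Many
  sparse cuts via higher eigenvalues. Proceedings of STOC 2012.

\bibitem{m1} L. Miclo: On eigenfunctions of Markov processes on trees.
  Probab. Theory Related Fields {\bf 142} (2008).

\bibitem{m2} L. Miclo: On hyperboundedness and spectrum of Markov
  operators. Invent. Math. {\bf 200} (2015).

\bibitem{ot} S. Oveis Gharan, L. Trevisan: Partitioning into
  expanders. Proceedings of SODA 2014.

\end{thebibliography}

\end{document}
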